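\documentclass[12pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm,mathrsfs,paralist}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\vol}{\mathrm{vol}}

\title[Lagrangian chaos without hypoellipticity]{Lagrangian chaos and observable full-horseshoes for stochastic 2D Navier-Stokes equations without hypoellipticity}
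\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles advected by the 2D Navier-Stokes equations with a white noise on finitely many Fourier modes. The covariance is arbitrary, so a single Brownian motion is allowed. Suppose that the modes lie neither on a line through the origin nor on a circle about it. We prove that the Lagrangian flow has a positive Lyapunov exponent almost everywhere and has observable full-horseshoes, for every viscosity, every smooth deterministic force and every stationary measure. No bracket condition and no unique ergodicity is assumed. When there is no deterministic force, we determine all finite-mode noises which stir a fluid at rest chaotically.
\end{abstract}
\maketitle

\section{Introduction}

Particles in a randomly stirred fluid are expected to move chaotically unless the stirring is integrable for an obvious reason. For the stochastic 2D Navier-Stokes equations, Bedrossian, Blumenthal and Punshon-Smith \cite{BBP} proved that the Lagrangian Lyapunov exponent is positive when the lowest modes and all high modes are forced independently. Under the same assumptions, Huang and Zhang \cite{HZ} gave a pathwise form of this chaos: almost every sample has a full-horseshoe on any two disjoint balls.

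Cooperman and Rowan \cite{CR} reached finitely many forced modes, and proved exponential mixing as well. Their sine and cosine modes are driven by independent Brownian motions and satisfy the hypoellipticity condition of Hairer and Mattingly \cite{HM}. See \cite{NZZ,CZ,ACF} for bounded, mildly degenerate and mollified noises. All these works concern a controllable, uniquely ergodic velocity process, or a small perturbation of one. Such properties can fail when the noise has a symmetry, and degenerate noise can admit several stationary measures \cite{LLS}.

In this paper we show that Lagrangian chaos does not depend on these properties. The noise controls the particles even when it does not control the fluid.

\subsection{Random Lagrangian flow}
Let $\T^2=\R^2/(2\pi\Z)^2$, with normalized area $\vol$. Let $\HH$ be the space of divergence-free, mean-zero vector fields in $H^5$, with norm $|\cdot|$. Put $B(u,v)=\frac12P(u\cdot\nabla v+v\cdot\nabla u)$, where $P$ is the Leray projection. We consider
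\begin{equation}\label{NS}
\dd u_t=\big(\epsilon\Delta u_t-B(u_t,u_t)+f\big)\dd t+\sum_{j=1}^d g_j\,\dd W^j_t .
\end{equation}
Here $\epsilon>0$, $f\in\HH$ is smooth, $d\geq1$, and $W$ is a standard Brownian motion in $\R^d$. The fields $g_j\in\HH$ are linearly independent trigonometric polynomials. Let $E$ be their span and $\cK\subset\Z^2\setminus\{0\}$ the union of their Fourier supports. We call the noise \emph{exceptional} if $\cK$ lies on a line through the origin or on a circle centred at the origin. In that case $B$ vanishes on $E\times E$.

We use the following standard facts \cite[Chapter 2]{KS}.

\begin{proposition}
Equation \eqref{NS} has an ergodic stationary measure. Every stationary solution is continuous in time with values in $C^\infty$, and $\sup_{0\leq t\leq1}\|u_t\|_{H^s}$ has finite moments of all orders for every $s$.
\end{proposition}

Fix an ergodic stationary measure $\mu$. Let $\PP$ be the law on $\Omega=C(\R;\HH)$ of the two-sided stationary solution, and let $(\theta_t)$ be the shift. The \emph{Lagrangian flow} and its top Lyapunov exponent are given by
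\[
\frac{\dd}{\dd t}\varphi_t(\omega)x=u_t(\omega)(\varphi_t(\omega)x),\quad\varphi_0=\mathrm{id},\qquad
\lambda(\omega,x)=\lim_{t\to\infty}\frac1t\log\|D\varphi_t(\omega)(x)\|.
\]

\subsection{Main results and discussions}
As in \cite{HZ}, the flow has \emph{full-horseshoes} on disjoint closed balls $U_1,U_2$ if for almost every $\omega$ there is a set $J(\omega)\subset\Z_+$ of positive density with the following property. For each $s\in\{1,2\}^{J(\omega)}$, some point $x$ satisfies $\varphi_j(\omega)x\in U_{s(j)}$ for all $j\in J(\omega)$.

The \emph{Euler algebra} $\cA$ is the smallest linear space containing $E$ with $B(\cA,\cA)\subset\cA$. A \emph{cell} is an open orbit of the group generated by the flows of the fields in $\cA$. Cells depend only on $E$. They are needed because particles cannot cross a mirror line of the velocity field.

\begin{thm}\label{main}
Assume that the noise is not exceptional. For every $\epsilon>0$, every smooth $f$ and every ergodic stationary measure $\mu$:
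\begin{enumerate}[(a)]
\item $\lambda(\omega,x)>0$ for $\PP\times\vol$-almost every $(\omega,x)$;
\item there are finitely many cells, their union has full area, and the Lagrangian flow has full-horseshoes on any two disjoint closed balls whose interiors meet the same cell.
\end{enumerate}
\end{thm}

By ergodic decomposition, the theorem holds for all stationary measures.

\begin{rem}
If there is more than one cell, then all stream functions of $\cA$ are constant along some arc (Section \ref{cells}). Take $d=1$ and $g_1=\nabla^\perp(\cos x_1+\cos2x_2)$. The stream function of $B(g_1,g_1)$ is a non-zero multiple of $\sin x_1\sin2x_2$, and these two functions are not both constant on any arc. So this one Brownian motion produces full-horseshoes on any two disjoint balls. When $f=0$ the equation preserves even stream functions, so it is not hypoelliptic on $\HH$.
\end{rem}

If $f=0$ and the noise is exceptional, the solution started from rest is an Ornstein-Uhlenbeck process. We denote its Gaussian stationary measure by $\mu_0$.

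\begin{thm}\label{dich}
Let $f=0$. Let $\mu$ be an ergodic stationary measure, with $\mu=\mu_0$ if the noise is exceptional.
\begin{enumerate}[(a)]
\item Suppose that $\cK$ lies on a line through the origin, or that $d=1$ and $g_1$ is an eigenfunction of $\Delta$. Then $\lambda=0$ and there are no full-horseshoes.
\item In every other case, both conclusions of Theorem \ref{main} hold.
\end{enumerate}
\end{thm}

The proof has two new ingredients. The first is a coupling theorem which needs no non-degeneracy. Every small change of the noise can be forgotten by the fluid, at any prescribed exponential rate, through an absolutely continuous change of the later noise. Couplings by stabilization are familiar when the linearized equation is controllable \cite{HM,KNS}. Here there may be unstable directions out of reach of the noise, and we must show that the nonlinearity never excites them.

The particles do not forget the change. They are displaced by a diffeomorphism which, by Ledrappier's invariance principle \cite{L}, preserves every obstruction to chaos. This use of holonomies follows \cite{BGV,AV}. The second ingredient shows that there are many such diffeomorphisms. Otherwise a distribution with a point singularity would annihilate $\cA$, and we prove that $\cA$ is too large for this.

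We obtain no rate of mixing. We also do not treat general smooth noise profiles, or exceptional noises beyond Theorem \ref{dich}.

Section \ref{review} states the results from ergodic theory that we use. Section \ref{coupling} proves the coupling theorem, and Section \ref{symmetry} constructs the holonomies. Section \ref{algebra} studies the Euler algebra. Section \ref{proofs} completes the proofs.

\section{Lyapunov exponents and Pinsker partition for RDS}\label{review}

A positive sequence $c_n$ is \emph{tempered} if $\log c_n=o(n)$. We first state the multiplicative ergodic theorem \cite{R,GQ} in the form needed below.

\begin{proposition}\label{MET}
Let $M_n=M\circ\theta^n$ be a cocycle of compact operators on a separable Hilbert space, over an invertible probability-preserving map $\theta$, with $\log^+\|M\|$ integrable. Write $M_{j,n}=M_{n-1}\cdots M_j$.
\begin{enumerate}[(a)]
\item For every $\kappa$ there is a closed subspace $S$ of finite codimension, depending measurably on $(M_n)_{n\geq0}$, with $\limsup\frac1n\log\|M_{0,n}|_S\|\leq-\kappa$.
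\item Suppose that $\theta$ is ergodic and that $-\kappa$ is not one of the countably many exponents. Then there are $\delta>0$, a tempered sequence $c_j$ and complementary invariant projections $\pi_j^\pm$, with $\pi_j^+$ of finite rank, such that
\[
\|M_{j,n}\pi_j^-\|\leq c_je^{-(\kappa+\delta)(n-j)}\ \ (n\geq j),\qquad
\|M_{n,j}^{-1}\pi_j^+\|\leq c_je^{(\kappa-\delta)(j-n)}\ \ (n\leq j).
\]
The inverse is taken between the ranges of $\pi^+$.
\end{enumerate}
\end{proposition}

\begin{proposition}[{Ledrappier \cite{L}; see also \cite{AV}}]\label{Led}
Let $A$ be a $GL_2(\R)$-cocycle over an invertible probability-preserving map $\theta$, with $\log\|A^{\pm1}\|$ integrable and with equal Lyapunov exponents. Let $\mathscr B$ be a $\sigma$-algebra such that $\theta^{-1}\mathscr B\subset\mathscr B$, the $\theta^n\mathscr B$ generate, and $A$ is $\mathscr B$-measurable. Then every measurable $A$-invariant family of probability measures on the projective line is $\mathscr B$-measurable modulo null sets.
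\end{proposition}

Entropy and Pinsker partitions are always relative to the base.

\begin{proposition}\label{Pinsker}
Consider a two-sided random dynamical system of area-preserving $C^2$ diffeomorphisms of $\T^2$ over an ergodic base, with $\log^+\|\varphi_1^{\pm1}\|_{C^2}$ integrable.
\begin{enumerate}[(a)]
\item If $\lambda>0$ almost everywhere, then the Pinsker partition of $\PP\times\vol$ cuts almost every fibre into countably many sets of positive area. In particular there are countably many ergodic components, each of positive entropy.
\item Suppose that an ergodic invariant measure has positive entropy, and that its relatively independent self-joining over the Pinsker partition charges $(\Omega\times U_1)\times(\Omega\times U_2)$. Then there are full-horseshoes on the disjoint closed balls $U_1,U_2$.
\end{enumerate}
\end{proposition}

Part (a) is Pesin's argument with the absolute continuity of invariant manifolds; see \cite{LY,LQ} and the first part of the proof of \cite[Proposition 3.9]{HZ}. Part (b) is \cite[Lemma 4.6]{HZ}, which builds on \cite{HL}.

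\section{Asymptotic coupling without controllability}\label{coupling}

In this section the $g_j$ may be any linearly independent smooth fields. Write $gh=\sum_jg_jh_j$. The linearized equation with control $h$ is
\begin{equation}\label{lin}
\partial_tv=\epsilon\Delta v-2B(u_t,v)+gh(t).
\end{equation}
We write its solution as $v_t=J_t(\omega)v_0+\cC_t(\omega)h$. We enlarge $\Omega$ by an independent two-sided Brownian motion $\widetilde W$ in $\R^d$, and keep the same notation for the enlarged system.

\begin{proposition}\label{couple}
For every $K>0$ there are $T>0$ and random operators $(\Theta_t)_{t\geq T}$ on $\HH$, with $\sup_te^{Kt}\|\Theta_t\|<\infty$ almost surely, such that the following holds. For each $h\in L^2([0,T];\R^d)$ there are random points $\omega^y\in\Omega$, $y\in\R$, with these properties.
\begin{enumerate}[(a)]
\item The law of $\omega^y$ is absolutely continuous with respect to $\PP$, and $u_t(\omega^y)=u_t(\omega)$ for $t\leq0$.
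\item Let $v_t=\cC_th$ for $t\leq T$ and $v_t=\Theta_tv_T$ for $t\geq T$. Almost surely there is $C<\infty$ such that, for all small $y$ and all $t\geq0$,
\[
|u_t(\omega^y)-u_t(\omega)-yv_t|\leq Cy^2e^{-Kt}.
\]
\end{enumerate}
\end{proposition}

\subsection{A linear feedback}
Let $\cL(\omega)$ be the closure of $\bigcup_{\tau>0}\operatorname{Ran}\cC_\tau(\theta_{-\tau}\omega)$. It is the space of directions reached by the past noise, and it may be a proper subspace of $\HH$. Clearly
\[
J_t(\omega)\cL(\omega)+\operatorname{Ran}\cC_t(\omega)\subset\cL(\theta_t\omega).
\]
Since $\|B(a,b)\|_{H^4}\leq C|a||b|$, the energy estimate bounds $\|J_t\|$ and $\|\cC_t\|$ by $\exp(C\int_0^t(1+|u_s|^2)\dd s)$.

For $\eta\in(0,1)$, define independent Brownian motions
\[
W'=\sqrt{1-\eta^2}\,W+\eta\widetilde W,\qquad W''=\eta W-\sqrt{1-\eta^2}\,\widetilde W .
\]
Then $W=\sqrt{1-\eta^2}\,W'+\eta W''$. Our feedback will look at the future of $W'$ and will shift only $W''$.

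\begin{lemma}\label{feed}
There are $T$ and $\eta$, and a bounded Lipschitz function $Q=Q(u_0,(W'_t)_{t\geq0})$ with values in the compact operators from $\HH$ to $L^2([0,T];\R^d)$, such that $\theta_T$ is ergodic and
\[
q=\log\big(\|(J_T+\cC_TQ)|_{\cL}\|+e^{-4KT}\big)\qquad\text{satisfies}\qquad\EE q<-2KT .
\]
\end{lemma}

\begin{proof}
Proposition \ref{MET}(a) gives a closed subspace $S(\omega)$ of finite codimension on which $J_t$ decays at rate at least $5K$. By finite codimension, almost surely $\cL(\omega)\subset\operatorname{Ran}\cC_\tau(\theta_{-\tau}\omega)+S(\omega)$ for large $\tau$. Given $\delta>0$, fix $\tau$ for which this holds with probability at least $1-\delta$.

Let $Q_0w$ be the control $h$ on $[0,\tau]$ of least norm which minimizes the distance from $J_\tau w+\cC_\tau h$ to $S(\theta_\tau\omega)$. This defines a finite-rank operator depending on $u_0$ and $(W_t)_{t\geq0}$. Replace it by zero when its norm exceeds a large constant. With probability at least $1-2\delta$ we then have $(J_\tau+\cC_\tau Q_0)\cL\subset S(\theta_\tau\omega)$.

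For $T>\tau$, extend the controls by zero, so that
\[
J_T+\cC_TQ_0=J_{T-\tau}(\theta_\tau\omega)(J_\tau+\cC_\tau Q_0).
\]
The energy estimate and the $L^1$ ergodic theorem give, for $q$ formed with $Q_0$,
\[
\limsup_{T\to\infty}T^{-1}\EE q\leq-4K(1-2\delta)+C\delta,
\]
with $C$ independent of $\delta$. Take $\delta$ small and then $T$ large. All but countably many $T$ make $\theta_T$ ergodic.

Finally, approximate $Q_0$ almost surely by uniformly bounded Lipschitz functions of $(u_0,W)$, and then replace $W$ by $W'$ with $\eta$ small. The strict inequality survives by dominated convergence.
\end{proof}

\subsection{The nonlinear feedback}
Put $\theta=\theta_T$ and fix $h$. For real $y$, solve \eqref{NS} from $u_0$ with an additional control. The control is $yh$ on $[0,T]$ and $Q(\theta^n\omega)w_n$ on $[nT,(n+1)T]$ for $n\geq1$. Here $w_n=w_n(y)$ is the difference between the controlled solution and $u$ at time $nT$.

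We regard the control as a shift of $W''$, with $W'$ unchanged. It is predictable for the filtration generated by all of $W'$ and by the past of $(u,W'')$. Switch it off when its squared $L^2$ norm reaches a number $\tau$, and call the resulting point $\omega^{y,\tau}$. By Girsanov's theorem,
\begin{equation}\label{Gir}
\operatorname{Law}(\omega^{y,\tau})\ll\PP,\qquad\|\operatorname{Law}(\omega^{y,\tau})-\PP\|_{TV}\leq\sqrt\tau/\eta .
\end{equation}

Without switching off, we have
\[
w_{n+1}=M_nw_n+N_n(w_n),\qquad M_n=(J_T+\cC_TQ)(\theta^n\omega).
\]
The energy estimate also applies to complex perturbations. It gives an integrable function $R=C(1+\sup_{[0,T]}|u_t|^2)$ with the following property, where $R_n=R\circ\theta^n=o(n)$. The map $N_n$ is holomorphic on the complex ball $|w|\leq e^{-R_n}$, and there
\begin{equation}\label{step}
|M_nw+N_n(w)|\leq e^{R_n}|w|,\qquad|N_n(w)|\leq e^{R_n}|w|^2 .
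\end{equation}
The same bounds hold at intermediate times.

Fix $\kappa\in(KT,2KT)$ such that $-\kappa$ is not an exponent of $(M_n)$. Write $w_n(y)=\sum_{l\geq1}w_n^{(l)}y^l$ near $y=0$. The cocycle $(M_n)$ may be unstable outside $\cL$. The next claim says that this instability is never excited.

\begin{claim}\label{Taylor}
Almost surely, $\sup_ne^{\kappa n}|w_n^{(l)}|<\infty$ for every $l$.
\end{claim}

\begin{proof}
Otherwise there is an event of positive probability on which the same $l$ is the first index to fail. We work on this event. We shall show that $\partial_yw_n$ grows along a shifted path, although it lies in the space $\cL$ of that path, which is contracted.

\emph{Step 1: shrinking radii.} By minimality of $l$,
\[
w^{(l)}_{n+1}=M_nw_n^{(l)}+O(e^{-3\kappa n/2}).
\]
By Proposition \ref{MET}(b), this equation has a solution which is $O(e^{-\kappa n})$. The difference between the two solutions has a non-zero $\pi^+$ component. Hence $|w_n^{(l)}|\geq e^{-(\kappa-\delta/2)n}$ for all large $n$.

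Choose $\gamma=\gamma(\omega)\in(0,1]$ with $\gamma e^{-\kappa j}\leq e^{-R_j}$ for all $j$. Let $r_n\leq1$ be the largest radius of a complex disc about $0$ on which $w_1,\dots,w_n$ are holomorphic and $|w_j|\leq\gamma e^{-\kappa j}$. Cauchy's estimate and \eqref{step} give deterministic $c,C>0$ with
\[
cn\leq-\log r_n\leq Cn\qquad\text{for all large }n .
\]

Fix $\zeta>0$ with $\zeta\,\EE R<\kappa/4$, and then $I$ with $c(1+\zeta)^I>C+2$. Put $\alpha=1/(3I)$. For large $N$ set $n_i=\lfloor(1+\zeta)^iN\rfloor$, $0\leq i\leq I$. Since $r_{n_I}\leq e^{-N}r_{n_0}$, two consecutive indices $n=n_i$ and $n'=n_{i+1}$ satisfy $r_{n'}\leq e^{-3\alpha N}r_n$. So we can choose
\[
r\in\mathcal S_N=\{e^{-p\alpha N}:p=1,\dots,p_0\}\qquad\text{with}\qquad r_{n'}<r\leq e^{-\alpha N}r_n,
\]
where $p_0$ is deterministic and independent of $N$.

\emph{Step 2: growth of the derivative.} By \eqref{step} and the choice of $\zeta$, the functions $w_j$ with $n\leq j\leq n'$ are holomorphic on $|y|<r_n$ and bounded there by $e^{-\kappa n/2}$. As $r>r_{n'}$, some $j\in(n,n']$ has
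\[
\sup_{|y|\leq r}|w_j(y)|>\gamma e^{-\kappa j}.
\]
The function $z\mapsto w_j(rz)$ vanishes at $0$ and is bounded by $1$ on $|z|<e^{\alpha N}$. On the unit disc it is therefore a polynomial of degree bounded independently of $N$, up to a $C^1$ error $o(e^{-\kappa j})$.

Apply a norming functional and Remez's inequality to its derivative. For at least half of the $y\in[0,r]$ we get $r|w_j'(y)|\geq c'\gamma e^{-\kappa j}$. Cauchy's estimate gives $r|w_n'(y)|\leq2\gamma e^{-\alpha N}e^{-\kappa n}$. For these $y$ and large $N$,
\begin{equation}\label{grow}
|w_j'(y)|\geq e^{\alpha N/2}e^{-\kappa(j-n)}|w_n'(y)|,\qquad w_j'(y)\neq0 .
\end{equation}

\emph{Step 3: the shifted path is typical.} By Schwarz's lemma, for $|y|\leq r$ the squared norm of the control up to time $n'T$ is less than $\tau_N=C(e^{-2\alpha N}+Ne^{-\kappa N})$. Thus $\omega'=\omega^{y,\tau_N}$ is not switched off before $n'T$.

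The vector $w_k'(y)$ is the linear response along $\omega'$ to the $y$-derivative of the control. So it lies in $\cL(\theta^k\omega')$. Moreover
\[
w_{k+1}'=\big(J_T(\theta^k\omega')+\cC_T(\theta^k\omega')Q(\theta^k\omega)\big)w_k' .
\]
For $n\leq k<n'$ we have $\|Q(\theta^k\omega)-Q(\theta^k\omega')\|\leq Ce^{-\kappa n/2}$ and $\|\cC_T(\theta^k\omega')\|\leq e^{o(N)}$. Hence $|w_{k+1}'|\leq e^{q(\theta^k\omega')}|w_k'|$ for large $N$. By \eqref{grow}, $\omega'$ belongs to
\[
\mathcal B_N=\Big\{\max_{0\leq n<j\leq n_I}\ \sum_{k=n}^{j-1}(q\circ\theta^k+\kappa)\geq\alpha N/2\Big\}.
\]
It follows that
\[
\liminf_{N\to\infty}\sum_{r\in\mathcal S_N}\frac1r\int_0^r\PP(\omega^{y,\tau_N}\in\mathcal B_N)\,\dd y>0 .
\]
But $\EE q+\kappa<0$, so $\PP(\mathcal B_N)\to0$ by the ergodic theorem. By \eqref{Gir}, the sum is at most $p_0(\PP(\mathcal B_N)+\sqrt{\tau_N}/\eta)$, which tends to zero. This is a contradiction.
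\end{proof}

\begin{proof}[Proof of Proposition \ref{couple}]
On the space of sequences with norm $\sup_ne^{\kappa n}|z_n|$, consider the Lyapunov-Perron equation
\[
z_n=M_{1,n}\pi_1^-w_1(y)+\sum_{1\leq j<n}M_{j+1,n}\pi_{j+1}^-N_j(z_j)-\sum_{j\geq n}M_{n,j+1}^{-1}\pi_{j+1}^+N_j(z_j).
\]
By \eqref{step} and Proposition \ref{MET}(b), the sums define a holomorphic map near $0$ which vanishes to second order. So there is a unique small solution $z(y)$, holomorphic for small $y$.

By Claim \ref{Taylor}, the Taylor coefficients of $(w_n(y))$ belong to this space. They therefore satisfy the same equation order by order, and $w_n(y)=z_n(y)$. In particular, for small $y$ the control has norm less than $1$.

Set $\omega^y=\omega^{y,1}$. Let $\Theta_t$ be the orthogonal projection onto $\cL(\theta\omega)$, followed by the linearized feedback evolution from $T$ to $t$. Lemma \ref{feed} gives the bound on $\Theta_t$. Part (a) is \eqref{Gir}, and part (b) follows from $\kappa>KT$ and \eqref{step}.
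\end{proof}

\section{Holonomies of the Lagrangian flow}\label{symmetry}

\subsection{Invariant structures}
Let $\Phi(\omega,x)=(\theta_1\omega,\varphi_1(\omega)x)$. Put $A_0(\omega,x)=D\varphi_1(\omega)(x)$, $A_n=A_0\circ\Phi^n$ and $A^{(n)}=A_{n-1}\cdots A_0$.

On the invariant set $Z=\{\lambda=0\}$, choose an invariant family $\nu_{\omega,x}$ of probability measures on the projective line, measurable with respect to $(A_n)_{n\in\Z}$. Such a family exists because the fibre is compact. The set $Z$ is determined by $(A_n)_{n<0}$. So is $\nu$, by Proposition \ref{Led} applied to the inverse cocycle.

\begin{lemma}\label{IP}
There are $K_1$ and a subset of full measure in $Z$ with the following property. Let $(\omega,x)$ and $(\omega',x')$ belong to it, with matrices $A_n$ and $A'_n$. If $\|A_n-A_n'\|=O(e^{-K_1n})$ as $n\to+\infty$, then $H=\lim(A^{(n)})^{-1}A'^{(n)}$ exists and $H_*\nu_{\omega',x'}=\nu_{\omega,x}$.
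\end{lemma}

\begin{proof}
For $t\in[0,1)$ let $p_n=\lceil4\log_2\|A_n\|+10+t\rceil$ and $P_n=p_0+\dots+p_n$. Round the entries of $A_n$ down to the grid $t+2^{-P_n}\Z$, obtaining $\hat A_n$. Let $\mathscr B=\sigma(p_n,\hat A_n:n\geq0)$. The grids are nested, so $\Phi^{-1}\mathscr B\subset\mathscr B$. The iterates of $\mathscr B$ generate $\sigma(A_n:n\in\Z)$.

The matrices $H_n=(\hat A^{(n)})^{-1}A^{(n)}$ satisfy
\[
\|H_{n+1}H_n^{-1}-I\|\leq4\|A_n\|2^{-P_n}\prod_{j<n}4\|A_j\|^2\leq2^{-n-3}.
\]
So they converge to a matrix $H_\infty$ which is uniformly bounded together with its inverse. In the product $(H_\infty\circ\Phi)A_0H_\infty^{-1}$ the unrounded matrices cancel, so this cocycle is $\mathscr B$-measurable. By Proposition \ref{Led}, $(H_\infty)_*\nu$ is a function of $(p_n,\hat A_n)_{n\geq0}$ almost everywhere on $Z$.

There is an integer $K_1$ such that almost surely $P_n\leq K_1n$ for large $n$. By the Borel-Cantelli lemma and Fubini's theorem, we can choose $t$ so that almost surely, for large $n$:
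\begin{itemize}
\item the entries of $A_n$ are at distance at least $n^{-2}2^{-K_1n}$ from $t+2^{-K_1n}\Z$;
\item the number $4\log_2\|A_n\|+t$ is at distance at least $n^{-2}$ from $\Z$.
\end{itemize}
For large $m$, the points $\Phi^m(\omega,x)$ and $\Phi^m(\omega',x')$ then have the same rounded data. Hence $(H_\infty\circ\Phi^m)A^{(m)}$ and its primed counterpart send $\nu_{\omega,x}$ and $\nu_{\omega',x'}$ to the same measure. In the quotient of these two matrices the rounded products cancel, leaving $H$.
\end{proof}

Fix also a measurable set $\cR\subset\Omega\times\T^2\times\T^2$ which depends only on the velocity path and the two points, and is invariant under the time-one two-point motion. Let $G_\omega$ be the group of area-preserving $C^1$ diffeomorphisms which preserve $Z_\omega$, $\nu_\omega$ and $\cR_\omega$ modulo null sets. It is closed under $C^1$ convergence.

By Gronwall's inequality and the ergodic theorem, there is a constant $K_0$ such that almost surely
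\[
\|D\varphi_t\|_{C^1}\leq Ce^{K_0t},\qquad\|\varphi_t^*w\|_{C^2}\leq Ce^{K_0t}|w|\qquad(t\geq0,\ w\in\HH).
\]
Apply Proposition \ref{couple} with $K>3K_0+K_1+1$, and define the divergence-free $C^2$ fields
\[
\xi_h=\int_0^\infty\varphi_t^*v_t\,\dd t .
\]
They depend linearly and continuously on $h$.

\begin{proposition}\label{sym}
Almost surely, the flow of every field in the $C^2$ closure of $\{\xi_h\}$ lies in $G_\omega$.
\end{proposition}

\begin{proof}
Since $G_\omega$ is closed and $L^2$ is separable, it suffices to treat one $h$. The maps $\psi_t^y=\varphi_t(\omega)^{-1}\varphi_t(\omega^y)$ form the flow of the field $\varphi_t^*(u_t(\omega^y)-u_t(\omega))$. For small $y$ they converge in $C^1$, at rate $e^{-(K-K_0)t}$, to an area-preserving diffeomorphism
\[
\psi^y=\mathrm{id}+y\xi_h+O_{C^1}(y^2).
\]
The orbits of $(\omega^y,x)$ and $(\omega,\psi^yx)$ approach each other at rate $e^{-(K-2K_0)t}$. Their matrices $A_n'$ and $A_n$ differ by $O(e^{-K_1n})$, and $(A^{(n)})^{-1}A'^{(n)}\to D\psi^y(x)$. In particular their exponents agree.

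Take $y=1/i$ with $i$ a large integer. By absolute continuity, almost surely $\omega^y$ is typical for all these $y$. Lemma \ref{IP} then shows that $\psi^y$ carries $(Z_{\omega^y},\nu_{\omega^y})$ to $(Z_\omega,\nu_\omega)$. These two structures coincide, because the two pasts coincide.

For $\cR$ we use Hopf's argument. Its indicator is an almost everywhere limit of Birkhoff averages of bounded uniformly continuous functions, and these may be taken forward or backward. So on a set of full measure it takes equal values at forward asymptotic points, and at backward asymptotic points. This gives $(\psi^y\times\psi^y)\cR_{\omega^y}=\cR_\omega=\cR_{\omega^y}$.

Thus $\psi^{1/i}\in G_\omega$. Finally, $(\psi^{1/i})^{\lfloor ti\rfloor}\to\exp(t\xi_h)$ in $C^1$.
\end{proof}

\subsection{Functionals which vanish on all holonomies}
Let $\ell$ be a continuous functional on divergence-free $C^2$ fields, and put $\ell_t(w)=\ell(\varphi_t^*w)$. Let $\rho_t\in H^{-5}$ solve the adjoint equation on $[0,T]$,
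\begin{equation}\label{adj}
-\partial_t\rho=\epsilon\Delta\rho-2B(u_t,\cdot)^*\rho+\ell_t,\qquad\langle\rho_T,w\rangle=\int_T^\infty\ell_t(\Theta_tw)\,\dd t .
\end{equation}
Then $\ell(\xi_h)=\int_0^T\langle\rho_t,gh(t)\rangle\dd t$. The next lemma adapts the bracket argument of \cite{MP,HM2}. It is pathwise, so $\ell$ may depend on $\omega$ in any way.

\begin{lemma}\label{bracket}
Almost surely, every $\ell$ which vanishes on all $\xi_h$ satisfies
\[
\langle\rho_0,a\rangle=0\qquad\text{and}\qquad\ell(a)=-\langle\rho_0,\epsilon\Delta a-2B(u_0,a)\rangle\qquad\text{for all }a\in\cA .
\]
\end{lemma}

\begin{proof}
Consider pairs $Y=(V,U)$ of continuous polynomial maps on smooth fields. We view $Y$ as the vector field $(u,x)\mapsto(V(u),U(u)(x))$. These pairs form a Lie algebra. It contains
\[
X=(\epsilon\Delta u-B(u,u)+f,\ u)\qquad\text{and}\qquad G_j=(g_j,0).
\]
The path $\bar u_t=u_t-gW_t$ is $C^1$. Set
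\[
F_Y(t,z)=\langle\rho_t,V(\bar u_t+gz)\rangle+\ell_t(U(\bar u_t+gz)),\qquad I_Y(t)=F_Y(t,W_t).
\]
The function $F_Y$ is a polynomial in $z\in\R^d$ with $C^1$ coefficients. By \eqref{adj} and $\partial_t\varphi_t^*U=\varphi_t^*[u_t,U]$,
\[
\partial_{z_j}F_Y(t,W_t)=I_{[G_j,Y]}(t),\qquad\partial_tF_Y(t,W_t)=I_{[X,Y]}(t).
\]

Fix a path $W$ with the usual quadratic variation along dyadic partitions. The quadratic variation of $I_Y$ is then $\int\sum_jI_{[G_j,Y]}^2\dd t$. So $I_Y\equiv0$ implies $I_{[G_j,Y]}\equiv0$. By iteration, all $z$-derivatives of $F_Y$ vanish at $W_t$. Hence $F_Y\equiv0$, and $I_{[X,Y]}\equiv0$ too.

By assumption $I_{G_j}\equiv0$. Thus $I_Y\equiv0$ on the ideal generated by the $G_j$ in the Lie algebra generated by $X$ and the $G_j$. Now
\[
[(a,0),X]=(\epsilon\Delta a-2B(u,a),\ a),\qquad[(a',0),[(a,0),X]]=(-2B(a,a'),0).
\]
So the ideal contains $(a,0)$ and $[(a,0),X]$ for every $a\in\cA$.
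\end{proof}

\begin{definition}
A point $x$ is \emph{singular} if there are a scalar distribution $r$, an integer $m$ and a non-zero real-analytic function $\sigma:\R^2\setminus\{0\}\to\mathbb C$, homogeneous of degree $-m$, such that
\[
\langle r,\operatorname{curl}a\rangle=0\quad\text{for all }a\in\cA,\qquad r-\sigma(D)\delta_x\in H^{m-3/4}.
\]
\end{definition}

Note that $\sigma(D)\delta_x\in H^s$ exactly when $s<m-1$. So the remainder is strictly smoother than the main term.

\begin{lemma}\label{jets}
Almost surely, at every non-singular point the $1$-jets of the fields $\xi_h$ fill $\R^2\oplus\mathfrak{sl}_2(\R)$.
\end{lemma}

\begin{proof}
Suppose that a non-zero functional $\ell$ of the $1$-jet at $x$ vanishes on all $\xi_h$. Let $n\in\{0,1\}$ be its order, and let $\delta>0$ be small. The path $\ell_t$ is bounded in $H^{-n-1-\delta}$ and Lipschitz in $H^{-n-2-\delta}$. Parabolic smoothing shows that $\rho_t$ is bounded in $H^{1-n-2\delta}$ on $[0,T/2]$. Modulo a smooth field, Duhamel's formula reads
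\[
\rho_0=(-\epsilon\Delta)^{-1}\ell+\int_0^{T/2}e^{\epsilon t\Delta}(\ell_t-\ell)\dd t-2\int_0^{T/2}e^{\epsilon t\Delta}B(u_t,\cdot)^*\rho_t\,\dd t .
\]
Both integrals lie in $H^{2-n-3\delta}$.

Define $r$ by $\langle r,\operatorname{curl}a\rangle=\langle\rho_0,a\rangle$, and put $m=3-n$. Then $r=\sigma(D)\delta_x$ modulo $H^{m-3\delta}$. Up to a non-zero constant, $\sigma(k)$ is $|k|^{-4}$ times the top-order part of $\ell$, evaluated at $k^\perp$ if $n=0$ and at $k^\perp\otimes k$ if $n=1$. These objects span $\R^2$ and $\mathfrak{sl}_2(\R)$ respectively, so $\sigma\neq0$. By Lemma \ref{bracket}, $x$ is singular.
\end{proof}

\section{The Euler algebra has no singular point in a cell}\label{algebra}

In this section the noise is not exceptional. We identify fields with their vorticities, and $\cA_{\mathbb C}$ is the complexification of $\cA$.

\subsection{Growth of the algebra}
\begin{lemma}\label{growth}
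There is $c>0$ such that, for large $N$, the space $\mathcal V_N$ of elements of $\cA_{\mathbb C}$ with Fourier support in $\{cN\leq|k|\leq N\}$ has dimension at least $cN^2$.
\end{lemma}

\begin{proof}
For $e_k=e^{ik\cdot x}$, the product $B(e_k,e_l)$ is a fixed non-zero multiple of
\[
(k\times l)(|k|^{-2}-|l|^{-2})e_{k+l}.
\]
Call $k,l$ \emph{admissible} if they are not collinear and have different lengths. Order $\Z^2$ by a linear form of irrational slope, and let $S$ be the set of leading exponents of elements of $\cA_{\mathbb C}$. If $k,l\in S$ are admissible, then $k+l\in S$.

Choose $g\in E$ with Fourier support $\cK$. Elgindi, Hu and \v Sver\'ak \cite{EHS} proved that a real solution of the Euler equations on $\T^2$ supported on finitely many modes is supported on a line through the origin or on a circle about it. If $\cA$ were finite-dimensional, the Euler solution starting from $g$ would stay in $\cA$ and contradict this. So $S$ is infinite.

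Suppose that $S$ lies on the line $\R k$, where $k$ is the leading exponent of $g$. As $\cA_{\mathbb C}$ is closed under conjugation and $S$ is infinite, some element $a$ has leading exponent $pk$ with $p>1$. Let $l$ be the highest exponent of $g$ off the line. Let $l'$ be that of $a$, if there is one.

If $|l|\neq|k|$, then $B(g,g)$ has leading exponent $k+l$, which is off the line. So $|l|=|k|$. In the same way $|l'|=p|k|$. The pairs $(pk,l)$ and $(k,l')$ are therefore admissible. Their sums are distinct, since $|(p-1)k+l|<p|k|$. The higher sum is the leading exponent of $B(g,a)$, and it is off the line. This is a contradiction.

Thus $S$ contains an admissible pair. We can replace one member by the sum and keep the pair admissible. On repeating this, the determinant stays fixed up to sign, the lengths are unbounded, and the vectors stay in the cone of the first pair. So we reach an admissible pair $k,l$ with an acute angle.

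For all integers $p,p'\geq1$, the vector $pk+p'l$ is then the leading exponent of an element of degree at most $C(p+p')$. Hence the elements of degree at most $N$ span at least $c'N^2$ dimensions. Requiring the modes with $|k|<cN$ to vanish removes only $O(c^2N^2)$ of them.
\end{proof}

Let $(a_j)$ be an $L^2$-orthonormal basis of the vorticities in $\mathcal V_N$. Along a subsequence there is a semiclassical measure $\fm$ on $\T^2\times\R^2$ (see \cite[Chapter 5]{Z}), defined by
\[
N^{-2}\sum_j\langle\operatorname{Op}_{1/N}(F)a_j,a_j\rangle\longrightarrow\int F(x,\xi)\,\dd\fm .
\]
It is supported in $\{c\leq|\xi|\leq1\}$, and it is non-zero by Lemma \ref{growth}. The sum $\sum_j\|\operatorname{Op}_{1/N}(F)a_j\|^2$ is at most the squared Hilbert-Schmidt norm of the operator, so $\fm$ has a bounded density. For $O\subset\T^2$ we write $\fm(O)$ for $\fm(O\times\R^2)$.

\subsection{Cells and singular points}\label{cells}
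Two elements with non-collinear leading exponents are not everywhere parallel. So $\Sigma=\{x:\cA(x)\neq\R^2\}$ is a proper real-algebraic subset of $\T^2$. It consists of finitely many points and analytic arcs. Each component of its complement lies in a cell. Hence there are finitely many cells, and their union has full area.

Call an arc of $\Sigma$ a \emph{wall} if different cells lie on its two sides. The boundary of a cell is contained in $\Sigma$ and is invariant under the flows of $\cA$. So every field of $\cA$ is tangent to every wall.

\begin{lemma}\label{null}
If a cell $O$ contains a singular point, then $\fm(O)=0$.
\end{lemma}

\begin{proof}
For $b\in\cA$, the operator $L_b=2B(b,\cdot)$ acts on vorticities as $b\cdot\nabla$ plus an operator of order $-1$. It generates a group on each $H^s$. For a trigonometric polynomial $a$, the series $\sum t^nL_b^na/n!$ converges in $C^\infty$ for $|t|<t_b$, with $t_b$ independent of $a$. So $e^{tL_b}$ preserves the $C^\infty$ closure of $\cA$ for small $t$, and hence for all $t$.

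Let $r$ witness that $x$ is singular, and let $\gamma_t$ be the flow of $b$. Then $r\circ e^{tL_b}$ annihilates $\cA$. By Duhamel's formula it differs from $(\gamma_t)_*r$ by an element of $H^{m-\delta}$, for any $\delta>0$. By the change of variables formula for conormal distributions \cite[Section 18.2]{H},
\[
(\gamma_t)_*\sigma(D)\delta_x=\tilde\sigma(D)\delta_{\gamma_tx}\quad\text{modulo }H^{m-\delta},\qquad\tilde\sigma=\sigma\circ D\gamma_t(x)^{\top}.
\]
The bounds are uniform for bounded $t$. Therefore all points of $O$ are singular.

Near a point of $O\setminus\Sigma$, compose the flows of two fields which are independent there. This gives witnesses $r_z=\sigma_z(D)\delta_z+r_z'$ for all nearby $z$, with $\sigma_z$ smooth in $z$ and $r_z'$ bounded in $H^{m-3/4}$. By Bessel's inequality,
\[
\sum_j|(\sigma_z(-D)a_j)(z)|^2=\sum_j|\langle r_z',a_j\rangle|^2\leq CN^{3/2-2m}.
\]
Multiply by $N^{2m-2}\chi(z)^2$, where $\chi$ is a cutoff, and integrate in $z$. In the limit we obtain $\int\chi(z)^2|\sigma_z(-\xi)|^2\dd\fm=0$. Each $\sigma_z$ is non-zero almost everywhere and $\fm$ has a density. Hence $\fm(O)=0$.
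\end{proof}

\begin{proposition}\label{nosing}
No point of a cell is singular.
\end{proposition}

\begin{proof}
By Lemma \ref{null}, it suffices to show that $\fm(O)>0$ for every cell $O$. The idea is that oscillations in one cell create a pressure, which would push on the walls of a cell without oscillations.

If the $1$-jets of $\cA$ at a point do not fill $\R^2\oplus\mathfrak{sl}_2(\R)$, a functional vanishing on them shows that the point is singular. Since $\fm\neq0$, Lemma \ref{null} gives $b_1,\dots,b_n\in\cA$ whose $1$-jets span at some point, and hence almost everywhere. The algebraic map
\[
\beta(x,\xi)=(b_1(x)\cdot\xi,\dots,b_n(x)\cdot\xi)
\]
is an immersion wherever the jets span and $\xi\neq0$, and there it is injective in $\xi$. So almost every conditional measure of $\fm$ on a fibre of $\beta$ is carried by finitely many points $(x_i,\xi_i)$, with distinct $x_i\notin\Sigma$.

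Let $\chi$ be a smooth, compactly supported function on a wall, with $\int\chi\,\dd s=0$. Put $Y=\nabla^\perp\Delta^{-1}(\chi\,\dd s)$. This field and its gradient are bounded off the wall. It is orthogonal to $\cA$, because stream functions are constant on the wall. Any velocity field $a\in\cA_{\mathbb C}$ is tangent to the wall, so integration by parts has no jump term:
\[
0=\langle B(a,\bar a),Y\rangle=-\int_{\T^2\setminus\Sigma}\operatorname{Re}(a\otimes\bar a):\nabla Y\,\dd x .
\]

Apply this to the fields with vorticity $F(L_{b_1}/iN,\dots,L_{b_n}/iN)a_j$, where $F$ is a polynomial with the factors in a fixed order, and sum over $j$. By Bessel's inequality the summed tensors are bounded uniformly in $x$ and $N$. So we may pass to the limit against the bounded function $\nabla Y$:
\[
\int|F(\beta)|^2\,|\xi|^{-4}\,(\xi^\perp\otimes\xi^\perp):\nabla Y(x)\,\dd\fm=0 .
\]
The functions $|F|^2$ span all polynomials. Hence the identity holds on almost every fibre of $\beta$, simultaneously for a countable dense set of $\chi$. On such a fibre we obtain a tensor
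\[
\mathsf R=\sum_iw_i\,\xi_i^\perp\otimes\xi_i^\perp\,\delta_{x_i},\qquad w_i>0,
\]
with $\langle\mathsf R,\nabla Y\rangle=0$ for every $\chi$. Let $\Delta p=\operatorname{div}\operatorname{div}\mathsf R$. The last identity says that the stream function of $\operatorname{div}\mathsf R-\nabla p$ is constant on each wall. In other words, the normal derivative of $p$ vanishes there.

If $\fm(O)=0$, we can choose the fibre so that no $x_i$ lies in $\overline O$. Then $p$ is harmonic near $\overline O$, and Green's formula gives $\int_O|\nabla p|^2=0$. By analyticity, $p$ is constant away from the $x_i$. But near $x_i$ it equals $\frac{w_i}{2\pi}(\xi_i^\perp\cdot\nabla)^2\log|x-x_i|$ plus a smooth function, and so it is unbounded. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{dich}}\label{proofs}

We use an elementary fact. Suppose that a family of $C^1$ vector fields spans the tangent space at every point of a connected manifold. Then a measurable function which is invariant almost everywhere under their flows is almost everywhere constant. This follows from Fubini's theorem in charts formed by composing the flows.

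\begin{proof}[Proof of Theorem \ref{main}]
(a) Fix a cell $O$ and a typical $\omega$. By Lemma \ref{jets} and Proposition \ref{nosing}, the $1$-jets of the $\xi_h$ are full at every point of $O$. So their lifts span the tangent space of the connected frame bundle $O\times SL_2(\R)$.

On this bundle define $F(x,A)=(A^{-1})_*\nu_{\omega,x}$ if $x\in Z_\omega$, and $F(x,A)=*$ otherwise. By Proposition \ref{sym}, $F$ is invariant under the lifted flows, and so it is constant. If the constant were a measure, it would be an $SL_2(\R)$-invariant probability measure on the projective line, and there is none. Hence $Z_\omega\cap O$ is null. The cells have full area, so (a) follows.

(b) The statement about cells was proved in Section \ref{cells}. If $\theta_1$ is not ergodic, we apply Proposition \ref{Pinsker} over each of its ergodic components. By (a), the Pinsker partition cuts almost every fibre into countably many atoms of positive area. Let $\cR$ be the set of $(\omega,x,x')$ with $x$ and $x'$ in the same atom. It is invariant under the two-point motion.

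By Proposition \ref{sym}, each flow $\exp(t\xi_h)$ permutes the atoms. By continuity in $t$, it fixes each of them. The $\xi_h$ span the tangent space on $O$, so almost surely $O$ lies in a single atom, modulo a null set.

Choose an ergodic component of $\PP\times\vol$ which charges $\Omega\times O$. It has positive entropy. If the interiors of $U_1$ and $U_2$ meet $O$, both balls have positive area in the atom containing $O$. So the joining in Proposition \ref{Pinsker}(b) charges $(\Omega\times U_1)\times(\Omega\times U_2)$, and there are full-horseshoes on $U_1,U_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
(a) If $\cK$ lies on a line, then $u_t$ is a shear in a fixed direction, and $\|D\varphi_t\|_\infty=O(t)$. If $d=1$ and $g_1$ is an eigenfunction, then $\varphi_t=\exp(\tau_tg_1)$, where $\tau_t=o(t)$ is the integral of a centred Ornstein-Uhlenbeck process.

In both cases $\|D\varphi_t\|_\infty=e^{o(t)}$, so $\lambda=0$. Only $e^{o(n)}$ orbits can be separated by a fixed distance up to time $n$. A full-horseshoe would give exponentially many.

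(b) By Theorem \ref{main}, we may assume that $\cK$ lies on a circle but not on a line, and that $d\geq2$. Then $\cA=E$ and $u_t\in E$. For $g\in E$ we have $\Delta g\in E$ and $B(u_0,g)=0$. By Lemma \ref{bracket}, every functional which vanishes on all $\xi_h$ vanishes on $E$. By the Hahn-Banach theorem and Proposition \ref{sym}, the flows of all $g\in E$ lie in $G_\omega$.

Some $g,g'\in E$ are not parallel almost everywhere. Indeed, let $k$ be the highest element of $\cK$ in the order of Lemma \ref{growth}. If all fields in $E$ were parallel, the leading exponents of $E_{\mathbb C}$ would be exactly $k$ and $-k$. An element with leading exponent $-k$ is a multiple of $e_{-k}$. So we would have $\cK=\{\pm k\}$, which is excluded. As in Section \ref{cells}, there are therefore finitely many cells, of full total area.

Almost every point lies in a maximal annulus of periodic orbits of $g$. The torus is not a sphere, so at least one end of this annulus is more than a point. That end contains a zero of $g$, and the period is unbounded near it. The period is an analytic function of the stream function, so its derivative is non-zero almost everywhere.

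On almost every orbit, the derivative of the flow of $g$ therefore drives every direction towards that of $g$. By Poincar\'e recurrence, $\nu_{\omega,x}$ is the Dirac mass at the direction of $g(x)$ for almost every $x\in Z_\omega$. The same holds for $g'$, so $Z_\omega$ is null.

Finally, the flows of $E$ fix each Pinsker atom. Hence each component of $\T^2\setminus\Sigma$ lies in one atom. These flows act transitively on each cell, so each cell lies in one atom too. We conclude as in the proof of Theorem \ref{main}(b).
\end{proof}

\end{document}
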